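# Stability of the Spence–Abel equation in all degrees, and bounded cohomology in rank one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hartnick and Ott proved that the five-term equation of the dilogarithm is Hyers–Ulam stable, with constants 11 and 6. We lower these to 7/5 and 1, the latter being optimal. We then prove stability of the analogous equation with any number of terms, over ℝ and over ℂ. This follows from our main result: for simple Lie groups of real rank one with finite centre, continuous bounded cohomology equals continuous cohomology in every degree.

## 1. Introduction

For $u:(0,1)\to\mathbb R$ and $0<x<y<1$ put
$$\tau u(x,y)=u(x)-u(y)-u\Big(\frac xy\Big)-u\Big(\frac{1-y}{1-x}\Big)+u\Big(\frac{x(1-y)}{y(1-x)}\Big).$$
Rogers' dilogarithm $L_2(x)=\mathrm{Li}_2(x)+\frac12\log x\log(1-x)$ satisfies
$$\tau L_2=-\zeta(2),\qquad L_2(x)+L_2(1-x)=\zeta(2).$$
In [HO2] the first right-hand side is printed as $0$, which is the equation satisfied by $L_2(1-x)$. This does not affect stability estimates, which involve only the difference from the exact solution.

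### Previous results

Hartnick and Ott [HO2] showed that if $L$ is measurable, $|\tau L+\zeta(2)|\le\epsilon$ and $L(x)+L(1-x)=C$, then
$$\|L-L_2\|_\infty\le 11\epsilon+6|C-\zeta(2)|.$$
Their unrounded constants are $1+16/\sqrt3$ and $1+8/\sqrt3$. The proof rests on the vanishing of $H^4_{cb}(\mathrm{PSL}_2(\mathbb R))$ [HO1].

That vanishing is a case of Monod's conjecture [M2, Problem A]: for a connected semisimple Lie group $G$ with finite centre, the comparison map $H^n_{cb}(G)\to H^n_c(G)$ is an isomorphism. Coefficients are real and trivial throughout. In rank one, surjectivity is classical. Injectivity was known in the following nontrivial cases:

- degree 2 [BuM1];
- degree 3 for real hyperbolic groups [Bl, BuM2, P] and complex hyperbolic groups [BS];
- degree 4 for $\mathrm{PSL}_2(\mathbb R)$ [HO1], and then for all real hyperbolic groups, by Bucher and Savini [BS].

For $\mathrm{PSL}_2(\mathbb R)$, Ott [O] proved the vanishing of strongly reducible classes in degrees above 2. Degree-four results in higher rank appear in [GCQ]. To my knowledge, no noncompact simple Lie group was known to satisfy the conjecture in all degrees, and degree 5 was open even for $\mathrm{PSL}_2(\mathbb R)$.

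### New results

Put $\Lambda(x)=L_2(1-x)/\zeta(2)$ and
$$K_0=\Big(1-\frac8\pi\arcsin\frac19\Big)^{-1}=1.3957\ldots<\frac75 .$$

**Theorem 1.** Let $L:(0,1)\to\mathbb R$ be measurable, with $|\tau L+\zeta(2)|\le\epsilon$ everywhere.

(a) If $L(x)+L(1-x)=C$ for all $x$, then
$$|L(x)-L_2(x)|\le K_0\,\epsilon+|C-\zeta(2)|\qquad\text{for every }x.$$
Neither coefficient can be replaced by a number less than $1$.

(b) Without any reflection hypothesis, $L$ is uniformly within $4\epsilon$ of one of the exact solutions $L_2+\gamma\Lambda$, $\gamma\in\mathbb R$.

The five-term equation is the first of an infinite sequence. For $\mathbb F=\mathbb R$ or $\mathbb C$, let $\mathcal C_k$ be the space of measurable, alternating, $\mathrm{PSL}_2(\mathbb F)$-invariant real functions on $\mathbb P^1(\mathbb F)^k$, modulo null sets. The *$(k+1)$-term equation* for $f\in\mathcal C_k$ is $\delta f=0$, where
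$$\delta f(z_0,\dots,z_k)=\sum_i(-1)^if(z_0,\dots,\widehat{z_i},\dots,z_k).$$
For $\mathbb F=\mathbb R$, in cross-ratio coordinates, $k=4$ gives the operator $\tau$ on functions with $f(1-x)=-f(x)$, and $k=5$ gives the six-term equation of [HO2, §2]. For $\mathbb F=\mathbb C$ and $k=4$ we get the equation of the Bloch–Wigner dilogarithm.

**Theorem 2.** For $\mathbb F=\mathbb R,\mathbb C$ and every $k\ge4$ there is $K_k<\infty$ with the following properties.

(a) Every bounded $R\in\mathcal C_{k+1}$ with $\delta R=0$ equals $\delta b$ for some $b\in\mathcal C_k$ with $\|b\|_\infty\le K_k\|R\|_\infty$.

(b) If $f\in\mathcal C_k$ and $\|\delta f\|_\infty\le\epsilon$, then there is $g\in\mathcal C_k$ with $\delta g=0$ and $\|f-g\|_\infty\le K_k\epsilon$.

The case $k=4$ follows from [HO1, HO2] over $\mathbb R$ and from [BS] over $\mathbb C$. The cases $k\ge5$ are new. They follow from Monod's conjecture in rank one.

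**Theorem 3.** Let $G$ be a connected simple Lie group of real rank one with finite centre. Then $H^n_{cb}(G)\to H^n_c(G)$ is an isomorphism for every $n$. In particular,
$$H^n_{cb}(\mathrm{PSL}_2(\mathbb R))=0\quad(n\ge3),\qquad H^n_{cb}(\mathrm{PSL}_2(\mathbb C))=0\quad(n\ge4).$$

We do not determine the best coefficient of $\epsilon$ in Theorem 1(a), which lies in $[1,K_0]$. The constants in Theorem 2 are not explicit.

Section 2 proves Theorem 1 and is elementary. Sections 3–6 prove Theorems 2 and 3 and are independent of it.

## 2. The five-term equation

**Proposition 4.** If $f:(0,1)\to\mathbb R$ is measurable, $f(1-x)=-f(x)$ and $|\tau f|\le\epsilon$, then $|f|\le K_0\epsilon$ everywhere.

*Proof.* **Step 1: a symmetric form of the equation.** The function
$$J(t)=2t-1-\frac2t-\frac2{t-1}$$
satisfies $J(1-t)=J(1/t)=-J(t)$ and maps $(0,1)$ diffeomorphically onto $\mathbb R$. Write $f=g\circ J$ with $g$ odd, and extend $f$ to $F=g\circ J$ on $\mathbb R\setminus\{0,1\}$. Then $F(1-t)=F(1/t)=-F(t)$.

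Fix $z\in(0,1)$. The maps
$$v_0t=t,\qquad v_1t=\frac zt,\qquad v_2t=\frac{t-z}{t-1},\qquad v_3t=\frac{z(t-1)}{t-z}$$
form a Klein four-group $V$. We have
$$\frac{1-t}{1-z}=\frac1{1-v_2t},\qquad \frac{z(1-t)}{t(1-z)}=\frac{v_3t}{v_3t-1}.$$
Hence the formula defining $\tau$ gives $\tau F(z,t)=f(z)-\sum_jF(v_jt)$. This equals $\tau f(z,t)$ for $z<t<1$, and $-\tau f(t,z)$ for $0<t<z$. Every $V$-orbit in $\mathbb R\setminus\{0,z,1\}$ meets $(0,1)$, so
$$\Big|f(z)-\sum_{j=0}^3F(v_jt)\Big|\le\epsilon\qquad(t\in\mathbb R\setminus\{0,z,1\}).\tag{1}$$

**Step 2: an invariant measure.** For $\operatorname{Im}w>0$ let $\mu_w$ be the harmonic measure $\frac{\operatorname{Im}w}{\pi|t-w|^2}dt$ on $\mathbb R$. Take
$$w=z+i\sqrt{z(1-z)}=\tfrac12(1+e^{i\phi}),\qquad 0<\phi<\pi.$$
Then $v_1w=\bar w$ and $v_3w=w$, so $\mu_w$ is $V$-invariant.

The map $J$ sends the upper half-plane to itself and has real boundary values. Composing Poisson extensions with $J$ therefore gives $J_*\mu_w=\mu_{J(w)}$. Direct computation gives
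$$J(w)=a+ib,\qquad a=\cos\phi,\quad b=\sin\phi+\frac4{\sin\phi}.$$
Thus $|a|\le1$, $b\ge5$, and
$$\frac{|a|}b=\frac{|\cos\phi|\sin\phi}{5\sin^2\phi+4\cos^2\phi}\le\frac1{\sqrt{80}}.\tag{2}$$

**Step 3: growth.** Let $z$ range over a compact subset of $(0,1)$. The densities of $\mu_{J(w)}$ are then uniformly $O((1+s^2)^{-1})$. So there is $N$ such that $\mu_w\{|F|>N\}<1/4$ for all these $z$. By $V$-invariance, for each such $z$ some $t\notin\{0,z,1\}$ has $|F(v_jt)|\le N$ for all $j$. By (1), $f$ is locally bounded.

Put $m(r)=\sup_{[r,1-r]}|f|$. The identity
$$\tau f(z,\sqrt z)=f(z)-2f(\sqrt z)+2f\Big(\frac{\sqrt z}{1+\sqrt z}\Big),$$
applied for $r\le z\le1/2$, gives $m(r)\le\epsilon+4m(\sqrt r/2)$ when $r\le1/4$. Hence $m(2^{-2-2^j})=O(4^j)$. It follows that $|g(s)|=O(\log^2(2+|s|))$.

**Step 4: contraction.** We can now integrate (1) against $\mu_w$. Since $g$ is odd,
$$\Big|f(z)-4\int_0^\infty g(s)p_z(s)\,ds\Big|\le\epsilon,\tag{3}$$
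where
$$p_z(s)=\frac b\pi\Big(\frac1{(s-a)^2+b^2}-\frac1{(s+a)^2+b^2}\Big).$$
Both denominators are at least $(s^2+b^2)/2$, so
$$|p_z(s)|\le\frac{16bs}{\pi(s^2+b^2)^2}\le\frac3{1+s^2}.$$
By (3) and Step 3, $f$ is bounded.

The kernel $p_z$ has constant sign on $(0,\infty)$. By (2),
$$\int_0^\infty|p_z|=\frac2\pi\arctan\frac{|a|}b\le\frac2\pi\arctan\frac1{\sqrt{80}}=\frac2\pi\arcsin\frac19.$$
So (3) gives $\sup|f|\le\epsilon+\frac8\pi\arcsin\frac19\cdot\sup|f|$. The factor is less than $2/(\pi\sqrt5)<2/7$, and the claim follows. ∎

*Proof of Theorem 1.* We have $\tau1=-1$, $\tau\Lambda=0$ and $\Lambda(x)+\Lambda(1-x)=1$. The range of $\Lambda$ is $(0,1)$.

(a) Apply Proposition 4 to $L-L_2-(C-\zeta(2))\Lambda$. The examples $L_2+\epsilon(2\Lambda-1)$ and $L_2+\gamma\Lambda$ give the two lower bounds.

(b) Put $u=L-L_2$ and $\sigma(x)=\frac12(u(x)+u(1-x))$. With $y'=x/y$, $a=\frac{1-y}{1-x}$ and $a'=\frac{1-y'}{1-x}$, we have
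$$\tau u(x,y)=u(x)-u(y)-u(y')-u(a)+u(1-a').$$
Hence $\tau u(x,y)-\tau u(x,y')=2\sigma(a')-2\sigma(a)$. Every pair $a,a'\in(0,1)$ with $a+a'>1$ occurs: take $y=(1-a)/a'$ and $y'=(1-a')/a$. As $\sigma$ is symmetric about $1/2$, its oscillation is at most $\epsilon$.

After subtracting a multiple of $\Lambda$ from $u$, we may therefore assume $|\sigma|\le\epsilon/2$. The function $f=u-\sigma$ satisfies $f(1-x)=-f(x)$ and
$$\tau f(x,y)=\tfrac12\big(\tau u(x,y)+\tau u(x,y')\big)-\sigma(x)+\sigma(y)+\sigma(y').$$
So $|\tau f|\le\frac52\epsilon$, and $|u|\le\frac75\cdot\frac52\epsilon+\frac12\epsilon=4\epsilon$. ∎

## 3. Reduction of Theorems 2 and 3 to two propositions

Let $X$ be the symmetric space of $G$, with distance $|xy|$. It is a Gromov hyperbolic Hadamard manifold, and $G$ is transitive on its unit tangent bundle. We use the following standard facts.

**(F1)** The complexes $C_b(X^{\bullet+1})^G\subset C(X^{\bullet+1})^G$ of continuous invariant functions, with differential $\delta$, compute $H^*_{cb}(G)$, $H_c^*(G)$ and the comparison map [M1, §7.4; Gu, Ch. III]. In particular we may assume that $G$ has trivial centre.

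**(F2)** $G$ has a torsion-free cocompact lattice $\Gamma$ [Bo], which acts freely on $X$. Restriction $H^*_{cb}(G)\to H_b^*(\Gamma)$ is injective [M1, §8.6].

**(F3)** The complex $L^\infty_{\rm alt}((\partial X)^{\bullet+1})^G$ computes $H^*_{cb}(G)$ [M1, §7.5].

**(F4)** Integration over geodesic simplices identifies the invariant forms $\Omega^n(X)^G$ with $H^n_c(G)$ [D]. For $n\ge2$ these simplices have bounded volume [IY], so the comparison map is onto. It is an isomorphism for $n\le2$ [BuM1].

Define the *excess* of $x\in X^{q+1}$ by
$$e(x)=\sum_{i=1}^q|x_{i-1}x_i|-|x_0x_q|,$$
and put $U_q(R)=\{x: e(x)\le R\}$. By the triangle inequality, deleting an entry does not increase the excess. Tuples of excess zero lie in order along a geodesic.

Let $C_q(X)$ be the real vector space with basis $X^{q+1}$, with the usual boundary $\partial$ and the $\ell^1$-norm.

**Proposition 5.** There is a $\Gamma$-equivariant chain map $\varphi:C_*(X)\to C_*(X)$, bounded in each degree, such that $\varphi_0=\mathrm{id}$ and $\varphi_q$ takes values in the span of $U_q(R_q)$ for some $R_q<\infty$.

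**Proposition 6.** Let $n\ge3$. Every class in the kernel of $H^n_{cb}(G)\to H_c^n(G)$ has a representative $c'\in C_b(X^{n+1})^G$ of the form $c'=\delta b$, where $b$ is $G$-invariant and bounded on $U_{n-1}(R)$ for every $R$.

*Proof of Theorem 3.* By (F4), only injectivity for $n\ge3$ remains. Take $c'=\delta b$ as in Proposition 6. Define $h_0=0$ and, for $x\in X^{q+1}$,
$$h_q(x)=x_0*\big(\varphi_q x-x-h_{q-1}\partial x\big),$$
where $x_0*$ prepends $x_0$. By induction, each $h_q$ is bounded and $\Gamma$-equivariant, and $\varphi-\mathrm{id}=\partial h+h\partial$. Therefore
$$c'=\delta\big(b\circ\varphi_{n-1}-c'\circ h_{n-1}\big).$$
The cochain in parentheses is bounded and $\Gamma$-invariant. Restricting it to a $\Gamma$-orbit shows that $[c']$ vanishes in $H^n_b(\Gamma)$. By (F2), $[c']=0$. ∎

*Proof of Theorem 2.* Here $\dim X\le3$, so $H^k_{cb}(\mathrm{PSL}_2(\mathbb F))=0$ for $k\ge4$. By (F3), $\delta$ maps the Banach space of bounded elements of $\mathcal C_k$ onto the Banach space of bounded cocycles in $\mathcal C_{k+1}$. The open mapping theorem gives (a). For (b), apply (a) to $R=\delta f$ and put $g=f-b$. ∎

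## 4. Proof of Proposition 5

This is a coarse version of the aligned chains that Bucher and Monod introduced for trees [BM]; compare also [M3]. The reversal
$$\rho(x_0,\dots,x_q)=(-1)^{q(q+1)/2}(x_q,\dots,x_0)$$
is an involutive chain map.

**Lemma 7.** Let $x\mapsto\bar x$ be a surjection from a finite set $S$ onto the vertices of a tree. Call a tuple in $S$ *monotone* if its image lies in order along a geodesic, with repetitions allowed. Let $P_*$ be the chain complex spanned by monotone tuples. Then every $\rho$-invariant cycle of positive degree in $P_*$ bounds a $\rho$-invariant chain in $P_*$.

*Proof.* Choose a section $u\mapsto\tilde u$ of the surjection. Define a chain map $\psi:P_*\to P_*$ by
$$\psi_0(x)=\tilde{\bar x},\qquad\psi_1(x,y)=\sum_{i=1}^l(\tilde u_{i-1},\tilde u_i),\qquad\psi_q=0\quad(q\ge2),$$
where $u_0,\dots,u_l$ is the edge path from $\bar x$ to $\bar y$.

For a monotone tuple $x$, let $P(x)$ be spanned by the tuples whose images lie on $[\bar x_0,\bar x_q]$, in order from $\bar x_0$ to $\bar x_q$. Prepending $x_0$ shows that this subcomplex is acyclic. It contains $x$, $\psi x$, and $P(x')$ for each face $x'$ of $x$. By the acyclic carrier theorem, $\psi$ is homotopic to the identity.

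So each cycle $z$ can be written as $\psi z+\partial w$. In degrees at least 2, $\psi z=0$. In degree 1, $\psi z$ is a cycle made of directed edges of a tree. It is thus a combination of chains $(\tilde u,\tilde v)+(\tilde v,\tilde u)$, on which $\rho=-1$. In both cases, if $\rho z=z$ then $z=\partial\big(\frac12(w+\rho w)\big)$. ∎

**Lemma 8.** For all $q\ge1$, $N$ and $R$ there are $N',R',C$ with the following property. Every $\rho$-invariant cycle $z\in C_q(X)$ supported on at most $N$ tuples of excess at most $R$ bounds a $\rho$-invariant chain $w$, supported on at most $N'$ tuples of excess at most $R'$, with $\|w\|_1\le C\|z\|_1$.

*Proof.* Let $S_0$ be the set of points occurring in $z$, so $|S_0|\le(q+1)N$. Let $Y$ be the union of the segments from one of them to the others. Gromov's tree approximation theorem [GH, Ch. 2] gives a finite metric tree $T$ and a surjection $p:Y\to T$, isometric on each segment, such that
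$$|yy'|-D\le \operatorname{dist}_T(py,py')\le|yy'|.$$
Here $D$ depends only on $X$, $q$ and $N$.

Enlarge $S_0$ to $S$ by adding one preimage of each branch point of $T$. Then $|S|\le2|S_0|$, and we take $p(S)$ as the vertex set of $T$. Collapse all edges of length at most $R+D$. This gives a tree $\bar T$ and a surjection from $S$ onto its vertices.

If the path through a tuple of vertices of $T$ crosses each edge $E$ exactly $n_E$ times, then the excess of the tuple is
$$\sum_E2\lfloor n_E/2\rfloor\operatorname{length}(E).$$
The tuples of $z$ have excess at most $R+D$ in $T$. They therefore cross no surviving edge twice, and are monotone for $\bar T$. Conversely, by the same formula, a monotone $(q+2)$-tuple in $S$ has excess in $X$ at most $(q+1)\big(|S|(R+D)+D\big)$.

Lemma 7 now gives a filling with uniform $N'$ and $R'$. Since $|S|$ is bounded, only finitely many linear maps $\partial:P_{q+1}^\rho\to P_q^\rho$ occur, up to relabelling $S$. They act between finite-dimensional spaces, so $C$ can also be chosen uniformly. ∎

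To prove Proposition 5, put $\varphi_0=\mathrm{id}$ and $\varphi_1=\frac12(1+\rho)$. Suppose that $q\ge1$ and that the values of $\varphi_q$ on tuples are $\rho$-invariant, with uniformly bounded norm, support size and excess. For one tuple $x$ in each $\Gamma$-orbit in $X^{q+2}$, let $\varphi_{q+1}x$ be a filling of the cycle $\varphi_q\partial x$ given by Lemma 8. Extend equivariantly, which is possible because the action is free. Then $\varphi_{q+1}$ has the same properties, and induction completes the proof. ∎

## 5. Differential forms on tuples of bounded excess

We use a version of the simplicial de Rham complex [BSS] with growth conditions. The idea is that, relative to the diagonal, its cohomology can be computed on a single geodesic.

Fix $o\in X$, the Cartan decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak p$ at $o$, and a unit vector $H\in\mathfrak p=T_oX$. Put $a_t=\exp(tH)$ and
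$$A_q=U_q(0),\qquad W_q=\{t\in\mathbb R^{q+1}:t_0\le\dots\le t_q\}.$$
Embed $W_q$ in $A_q$ by $t\mapsto(a_{t_i}o)_i$. In each space, $\Delta$ denotes the set of constant tuples. All forms are smooth, up to the boundary where there is one. Define two spaces of forms.

- $\mathcal E^{p,q}$ consists of the $G$-invariant $p$-forms $\omega$ on $X^{q+1}$ such that the pointwise norms of $\omega$ and $d\omega$ are bounded on each $U_q(R)$.
- $\mathcal W^{p,q}$ consists of the $p$-forms $\omega$ on $W_q$, invariant under simultaneous translation of the $t_i$, such that $\omega$ and $d\omega$ are bounded.

Let $\delta$ be the alternating sum of the pullbacks by the face maps. Both $\mathcal E$ and $\mathcal W$ are first-quadrant double complexes, with total differential $\delta+(-1)^qd$.

**Proposition 9.** Let $n\ge3$, and let $\omega_q\in\mathcal E^{n-q,q}$, $0\le q\le n$, be the components of a total cocycle. If $\omega_0\in d\,\Omega^{n-1}(X)^G$, then this cocycle is a total coboundary. In particular, $\omega_n\in\delta\mathcal E^{0,n-1}$.

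A subscript $\Delta$ denotes the forms whose pullback to $\Delta$ is zero. A subscript $\circ$ denotes the forms that vanish near $\Delta$. By invariance, the latter vanish on $\{\max_i|x_0x_i|<\varepsilon\}$ for some $\varepsilon>0$ depending on the form.

Write $[x,y]_s$ for the point at fraction $s$ of the segment from $x$ to $y$. It is smooth in $(x,y,s)$. By convexity of the metric, it is 1-Lipschitz in each of $x$ and $y$. For a smooth homotopy $F$ we use the formula
$$F_1^*-F_0^*=dh_F+h_Fd,\qquad h_F\omega=\int_0^1\iota_{\partial_s}F^*\omega\,ds.\tag{4}$$

In Lemmas 10–12, $q\ge1$ is fixed and the differential is $d$.

**Lemma 10.** The inclusions $\mathcal E_\circ^{*,q}\subset\mathcal E_\Delta^{*,q}$ and $\mathcal W_\circ^{*,q}\subset\mathcal W_\Delta^{*,q}$ are quasi-isomorphisms.

*Proof.* Let $\chi(x)\in[0,1]$ be a smooth compactly supported function of $\sum_i|x_0x_i|^2$, equal to 1 near $\Delta$. Put $F_s(x)_i=[x_i,x_0]_{s\chi(x)}$.

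This homotopy is equivariant, preserves $W_q$, fixes $\Delta$, and does not increase any $|x_0x_i|$. It is stationary outside a set that is compact modulo $G$, or modulo translations in the case of $W_q$. Hence $F_1^*$ and $h_F$ preserve all four complexes. Since $F_1$ maps a neighbourhood of $\Delta$ into $\Delta$, (4) shows that $F_1^*$ is a homotopy inverse to each inclusion. ∎

The set $A_q\setminus\Delta$ is a submanifold with corners of $X^{q+1}$. It is parametrized by pairs $x_0\ne x_q$ together with the fractions $0\le s_1\le\dots\le s_{q-1}\le1$ at which the other points lie. Give it the induced metric. Let $\mathcal A_\circ$ be the complex of $G$-invariant forms on it that vanish near $\Delta$ and are bounded with bounded differential.

**Lemma 11.** Restriction $\mathcal E_\circ^{*,q}\to\mathcal A_\circ$ is a quasi-isomorphism.

*Proof.* For $x\in X^{q+1}$ put
$$S_i=\sum_{j=1}^i\sqrt{1+|x_{j-1}x_j|^2},\qquad r(x)_i=[x_0,x_q]_{S_i/S_q}.$$
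The map $r:X^{q+1}\to X^{q+1}$ is smooth and equivariant. It has image in $A_q$ and preserves $x_0$ and $x_q$. Its derivative is bounded, because $|d(S_i/S_q)|=O(1/S_q)$ and $|x_0x_q|\le S_q$.

For $\omega\in\mathcal A_\circ$, the form $r^*\omega$ vanishes when $|x_0x_q|$ is small, so it extends smoothly by zero across $\{x_0=x_q\}$. We obtain a chain map $r^*:\mathcal A_\circ\to\mathcal E_\circ^{*,q}$.

Let $x\in U_q(R)$. Then $|x_0x_i|+|x_ix_q|\le|x_0x_q|+R$. By hyperbolicity, $x_i$ is within $R/2+O(1)$ of the segment $[x_0,x_q]$. Moreover, the distances from $x_0$ to $x_i$ and to $r(x)_i$ both lie in $[S_i-R-q,S_i]$. Thus the distance from $x$ to $r(x)$ is bounded on $U_q(R)$.

Consequently the homotopy $F_s(x)_i=[x_i,r(x)_i]_s$ has bounded derivative on $[0,1]\times U_q(R)$, and maps this set into some $U_q(R')$. It does not increase $\max_i|x_0x_i|$, since balls are convex. Hence $h_F$ preserves $\mathcal E_\circ^{*,q}$; the bounds on $dh_F\omega$ follow from (4).

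The homotopy also preserves $A_q\setminus\Delta$ and fixes $x_0$ and $x_q$, so $h_F$ acts on $\mathcal A_\circ$ as well. By (4), $r^*$ is a homotopy inverse to restriction. ∎

**Lemma 12.** Restriction $\mathcal A_\circ\to\mathcal W_\circ^{*,q}$ is a quasi-isomorphism.

*Proof.* Let $M$ be the stabilizer in $G$ of the tangent vector $H$, and let $Q=[0,\infty)^q\setminus\{0\}$. For $\ell\in Q$ put $t_0=0$, $t_i=\ell_1+\dots+\ell_i$ and $|\ell|=t_q$. There is an equivariant diffeomorphism
$$G/M\times Q\to A_q\setminus\Delta,\qquad(gM,\ell)\mapsto(ga_{t_i}o)_i.$$

**The metric.** As the rank is one,
$$\mathfrak g/\mathfrak m=\mathbb RH\oplus\bigoplus_{\lambda>0}(\mathfrak g_\lambda\oplus\mathfrak g_{-\lambda}),$$
where $\mathfrak g_\lambda$ is the $\lambda$-eigenspace of $\operatorname{ad}H$. Projection to $\mathfrak p$ maps each of $\mathfrak g_{\pm\lambda}$ isomorphically onto the $\lambda^2$-eigenspace of $(\operatorname{ad}H)^2$ in $\mathfrak p$. These eigenspaces are orthogonal to each other and to $H$.

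Take a tangent vector $(Z,\dot\ell)$ at $(M,\ell)$, with $Z=hH+\sum_{\lambda\neq0} Z_\lambda$. Let $P_\lambda$ be the projection of $Z_\lambda$ to $\mathfrak p$. The $i$-th component of the image vector, translated back to $o$ by $a_{-t_i}$, is
$$(h+\dot t_i)H+\sum_{\lambda>0}\big(e^{-\lambda t_i}P_\lambda+e^{\lambda t_i}P_{-\lambda}\big).$$
On $\{|\ell|\ge\varepsilon\}$ the induced norm is therefore equivalent, with constants depending on $\varepsilon$, to
$$|h|+\|\dot\ell\|+\sum_{\lambda>0}\big(\|Z_\lambda\|+e^{\lambda|\ell|}\|Z_{-\lambda}\|\big).\tag{5}$$
The upper bound holds because $0\le t_i\le|\ell|$. For the lower bound, put $P'=e^{\lambda|\ell|}P_{-\lambda}$. The components $i=0$ and $i=q$ control $P_\lambda+e^{-\lambda|\ell|}P'$ and $e^{-\lambda|\ell|}P_\lambda+P'$. These control $P_\lambda$ and $P'$, since $e^{-\lambda|\ell|}\le e^{-\lambda\varepsilon}<1$.

**Bounded forms.** The invariant forms on $G/M$ make up the finite-dimensional algebra $B=(\bigwedge(\mathfrak g/\mathfrak m)^*)^M$. Assign the weight $(\lambda,0)$ to $\mathfrak g_\lambda^*$ and $(0,\lambda)$ to $\mathfrak g_{-\lambda}^*$, for $\lambda>0$. Assign the weight $(0,0)$ to the form $\eta$ dual to $H$, and add weights in products. Since $M$ fixes $H$ and preserves each eigenspace,
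$$B=\bigoplus_{u,v\ge0}B_{u,v},\qquad B_{0,0}=\operatorname{span}(1,\eta).$$

Choose a basis of $B$ consisting of forms $\beta_j\in B_{u_j,v_j}$ of pure degree. An invariant form on $G/M\times Q$ is uniquely a sum $\omega=\sum_j\beta_j\wedge\alpha_j$, where the $\alpha_j$ are forms on $Q$. If $\omega$ vanishes near $\Delta$, then (5) gives
$$\omega\text{ is bounded}\iff\|\alpha_j(\ell)\|=O(e^{v_j|\ell|})\text{ for every }j,\tag{6}$$
with Euclidean norms on the right.

Restriction to $W_q$ kills $B_{u,v}$ for $(u,v)\ne(0,0)$, and sends $\eta$ to the differential of the first coordinate. So each element of $\mathcal W_\circ^{*,q}$ is the restriction of a form $\alpha+\eta\wedge\alpha'$, where $\alpha,\alpha'$ vanish near $0$ and are bounded with bounded differentials. By (6), this form and its differential are bounded. Hence restriction is onto. Its kernel $\mathcal N$ consists of the forms with no $B_{0,0}$-component.

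**The kernel is acyclic.** Let $\xi$ be the vector field generating the flow $gM\mapsto ga_tM$. Contraction $\iota_\xi$ preserves each $B_{u,v}$. The Lie derivative $d\iota_\xi+\iota_\xi d$ commutes with $d$ and acts on $B_{u,v}\otimes\Omega^*(Q)$ by the scalar $v-u$. By (6), a closed element of $\mathcal N$ is a finite sum of closed eigenvectors in $\mathcal N$. Let $\omega$ be one of these, with eigenvalue $\mu$.

If $\mu\ne0$, then $\iota_\xi\omega/\mu$ is a primitive in $\mathcal N$.

If $\mu=0$, then every term $\beta_j\wedge\alpha_j$ of $\omega$ has $u_j=v_j>0$. Extend $\omega$ by zero to $\ell=0$, and apply (4) to the homotopy $(gM,s\ell)$. This gives a primitive $\sum_j\pm\beta_j\wedge\alpha_j'$ that vanishes near $\Delta$, with
$$\|\alpha_j'(\ell)\|\le C|\ell|\int_0^1e^{v_js|\ell|}\,ds\le\frac C{v_j}e^{v_j|\ell|}.$$
By (6), this primitive lies in $\mathcal N$. ∎

The remaining step uses the amenability of $\mathbb R$.

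**Lemma 13.** $H^n(\operatorname{Tot}\mathcal W)=0$ for $n\ge1$.

*Proof.* Let $\mathcal W_\infty\subset\mathcal W$ be the double subcomplex of forms whose coefficients have bounded derivatives of every order. Fix $q$, and choose a smooth probability density $\theta$ with compact support in the interior of the convex cone $W_q$.

Average (4) over the homotopies $t\mapsto t+sv$ with respect to $\theta(v)\,dv$. The averaged homotopy operator preserves both $\mathcal W^{*,q}$ and $\mathcal W_\infty^{*,q}$. The averaged endpoint map is a convolution, and sends $\mathcal W^{*,q}$ into $\mathcal W_\infty^{*,q}$. So the inclusion is a quasi-isomorphism for each $q$, and it suffices to treat $\mathcal W_\infty$.

Let $j_s(t_0,\dots,t_{q-1})=(-s,t_0,\dots,t_{q-1})$. On any compact subset of $W_{q-1}$, this maps into $W_q$ for all large $s$. Fix a nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$. For $\omega\in\mathcal W^{p,q}_\infty$ with $q\ge1$, put
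$$\kappa\omega=\lim_{N\to\mathcal U}\frac1N\int_N^{2N}j_s^*\omega\,ds.$$
By Arzelà–Ascoli the limit exists in $C^\infty_{\rm loc}$, and all its derivatives are bounded. Translating all the $t_i$ by $a$ amounts to shifting $s$ by $a$, which changes the average by $O(|a|/N)$. Thus $\kappa\omega\in\mathcal W_\infty^{p,q-1}$.

The cone identity $j_s^*\delta+\delta j_s^*=\mathrm{id}$ gives $\kappa\delta+\delta\kappa=\mathrm{id}$ for $q\ge1$. For $q=0$ and $p\ge1$ we have $\kappa\delta=\mathrm{id}$, because a constant map pulls a $p$-form back to zero. So the $\delta$-cohomology is concentrated in bidegree $(0,0)$, which proves the lemma. ∎

*Proof of Proposition 9.* Pullback to $\Delta$ gives exact sequences of double complexes
$$0\to\mathcal E_\Delta\to\mathcal E\to\mathcal D_X\to0,\qquad0\to\mathcal W_\Delta\to\mathcal W\to\mathcal D_{\mathbb R}\to0,$$
where $\mathcal D_X^{p,q}=\Omega^p(X)^G$ and $\mathcal D_{\mathbb R}^{p,q}=\Omega^p(\mathbb R)^{\mathbb R}$. Surjectivity follows by pulling back along the first coordinate. In both quotients, $\delta$ is alternately zero and the identity. Their total cohomology is therefore computed by projecting to $q=0$.

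In particular, $\operatorname{Tot}\mathcal D_{\mathbb R}$ has no cohomology in degrees at least 2. By Lemma 13, $H^n(\operatorname{Tot}\mathcal W_\Delta)=0$ for $n\ge3$.

Restriction $\mathcal E_\Delta\to\mathcal W_\Delta$ is a map of double complexes. By Lemmas 10–12 it is a quasi-isomorphism for each $q\ge1$, and for $q=0$ both sides vanish. Hence $H^n(\operatorname{Tot}\mathcal E_\Delta)=0$ for $n\ge3$. The first exact sequence now shows that
$$H^n(\operatorname{Tot}\mathcal E)\to H^n(\Omega^*(X)^G),\qquad[(\omega_q)]\mapsto[\omega_0],$$
is injective. ∎

## 6. Proof of Proposition 6

Let $c\in C_b(X^{n+1})^G$ with $c=\delta a$ for some $a\in C(X^n)^G$. We extend a smoothing of $c$ to a total cocycle in $\mathcal E$.

Choose a smooth $G$-invariant kernel $k(x,y)\ge0$, supported in $\{|xy|\le1\}$, with $\int_Xk(x,y)\,dy=1$.

Fix $q$. Let $\mathcal B^{p,m}$ be the space of $p$-forms on $X^{q+1}$ that depend smoothly on a parameter $y\in X^m$, with compact support in $y$ locally uniformly on $X^{q+1}$. For $\alpha\in\mathcal B^{p,m}$ and $\alpha'\in\mathcal B^{p',m'}$ put
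$$(\alpha\alpha')(y,y')=(-1)^{mp'}\alpha(y)\wedge\alpha'(y'),$$
$$D\alpha=d\alpha+(-1)^p\sum_{i=1}^m(-1)^{i-1}\int_X\alpha\,dy_i.$$
These are the usual tensor-product signs. They make $\mathcal B=\bigoplus\mathcal B^{p,m}$ an associative unital algebra with parity $p+m$, on which $D$ is an odd derivation with $D^2=0$.

For a continuous function $f$ on $X^m$, let $\langle f,\alpha\rangle$ be the integral of $f$ against the component of $\alpha$ with $m$ parameters. It is a smooth form on $X^{q+1}$. If $\alpha$ has form degree $p$, then
$$\langle f,D\alpha\rangle=d\langle f,\alpha\rangle+(-1)^p\langle\delta f,\alpha\rangle.\tag{7}$$

Let $\nu_i=k(x_i,\cdot)\in\mathcal B^{0,1}$. Then $D\nu_i=1+d\nu_i$. This element is even and $D$-closed. It is invertible because $d\nu_i\in\mathcal B^{1,1}$ is nilpotent. Hence the odd element
$$\Theta_i=\nu_i(1+d\nu_i)^{-1}=\sum_{j\ge0}(-1)^j\nu_i(d\nu_i)^j$$
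satisfies $D\Theta_i=1$. It follows that
$$D(\Theta_0\cdots\Theta_q)=\sum_{i=0}^q(-1)^i\Theta_0\cdots\widehat{\Theta_i}\cdots\Theta_q.\tag{8}$$

Define $\omega_q=\langle c,\Theta_0\cdots\Theta_q\rangle$. The product has components in $\mathcal B^{p,p+q+1}$, so $\omega_q$ is an invariant $(n-q)$-form, and $\omega_{n+1}=0$. Each $\omega_q$ is bounded, since $c$ is bounded and $\int\|d_xk(x,y)\|\,dy$ is a finite constant. As $\delta c=0$, (7) and (8) give
$$d\omega_0=0,\qquad d\omega_q=\delta\omega_{q-1}\quad(1\le q\le n),\qquad\delta\omega_n=0.$$
So $\omega_q\in\mathcal E^{n-q,q}$, and suitable signs make $(\pm\omega_q)$ a total cocycle.

Apply (7) to $a$ and $\Theta_0$. Since $\langle a,D\Theta_0\rangle=\langle a,1\rangle=0$, we get
$$\omega_0=\pm d\langle a,\Theta_0\rangle\in d\,\Omega^{n-1}(X)^G.$$
By Proposition 9, $\omega_n=\delta b$ for some $b\in\mathcal E^{0,n-1}$. Such a function $b$ is invariant and bounded on every $U_{n-1}(R)$.

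Finally, $\omega_n(x_0,\dots,x_n)=c(\nu_0,\dots,\nu_n)$, where an entry $\nu_i$ means integration against $k(x_i,y)\,dy$. By the prism identity, $\omega_n-c$ is the coboundary of the bounded continuous invariant cochain
$$(x_0,\dots,x_{n-1})\mapsto\sum_{i=0}^{n-1}(-1)^ic(x_0,\dots,x_i,\nu_i,\dots,\nu_{n-1}).$$
Thus $c'=\omega_n$ represents $[c]$ in $H^n_{cb}(G)$. This proves Proposition 6, and with it Theorems 2 and 3. ∎
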